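\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathptmx}
\usepackage[text={12.5cm,19cm},centering,paperwidth=17cm,paperheight=24cm]{geometry}
\usepackage{esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\VTr}{\underline{Tr}}

\begin{document}

\title{\textbf{A sharp Lieb-Thirring inequality\\ in dimensions two, three and four}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the optimal constant in the Lieb-Thirring inequality for the sum of the negative eigenvalues of $-\Delta+W+V$ in dimensions $d=2,3,4$, where $W$ is an arbitrary background potential with $-\beta\Delta+W\geq0$ and $1/2\leq\beta<1$. In dual form, this is the sharp lower bound on the kinetic energy of any number of fermions by $\beta$ times the von Weizs\"acker term plus a multiple of the Thomas-Fermi term. The only optimizers have one particle, and no periodic state is optimal. In 3D the constant is better than the one which would follow from the Lieb-Thirring conjecture. The proof rests on a sharp Gagliardo-Nirenberg inequality for matrix-valued functions, whose constant does not depend on the size of the matrices.
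\end{abstract}

\bigskip

The best constant in the Lieb-Thirring inequality~\cite{LT75,LT76} is decided by a competition between states with one particle, finite clusters, crystals and the uniform Fermi gas~\cite{FGL-periodic}. In one dimension this competition has recently been settled~\cite{RS,OAI1}. In higher dimensions it is open for the sum of the eigenvalues, which is the case needed in quantum mechanics. In this paper we solve it in dimensions two, three and four for the version of the inequality that allows a background potential or, dually, contains a gradient term. This version depends on a parameter $0\leq\beta<1$, and $\beta=0$ is the original inequality. We obtain the exact constant and all the optimal states for $\beta\geq1/2$. The original conjecture remains open.

\section{The Lieb-Thirring inequality with a background potential}

Throughout the paper we set
$$p=1+\frac2d.$$
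We write $\lambda_n(H)$ for the $n$th min-max level of the quadratic form of $H$ on $C_c^\infty(\R^d)$, and $a_-=\max(0,-a)$. The inequality of Lieb and Thirring for the sum of the eigenvalues reads
\begin{equation}
\sum_{n\geq1}\lambda_n(-\Delta+V)_-\leq L_{1,d}\int_{\R^d}V_-^{1+\frac d2}.
\label{eq:LT}
\end{equation}
It is dual to the kinetic energy inequality
\begin{equation}
\tr(-\Delta)\Gamma\geq K_d\int_{\R^d}\rho_\Gamma^p,\qquad L_{1,d}=\frac2{d+2}\,(pK_d)^{-\frac d2},
\label{eq:LT_dual}
\end{equation}
for density matrices $0\leq\Gamma\leq1$ on $L^2(\R^d)$, with density $\rho_\Gamma(x)=\Gamma(x,x)$. Both constants are understood to be optimal.

Two families of states give upper bounds on $K_d$. The uniform Fermi gas gives the semiclassical, or Thomas-Fermi, constant $K_d^{\rm sc}$. States of rank one give the Gagliardo-Nirenberg constant $K_d^{(1)}$. To describe the latter, let $Q$ be the positive, radial and decreasing solution in $H^1(\R^d)$ of
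\begin{equation}
-\Delta Q+Q=Q^{2p-1}.
\label{eq:Q}
\end{equation}
It is smooth, and $Q$ and $\nabla Q$ decay exponentially~\cite{BL83}. By~\cite{Weinstein,Kwong} we have
\begin{equation}
\|f\|_2^{\frac4d}\int_{\R^d}|\nabla f|^2\geq K_d^{(1)}\int_{\R^d}|f|^{2p},\qquad K_d^{(1)}=\frac1p\|Q\|_2^{\frac4d},
\label{eq:GN}
\end{equation}
with equality only for the multiples of the translates and dilates of $Q$, which we call solitons. The dual constant is the one-bound-state constant
$$L^{(1)}_{1,d}=\frac2{d+2}\,\big(pK^{(1)}_d\big)^{-\frac d2}=\Big(\int_{\R^d}Q^{2p}\Big)^{-1}.$$

Lieb and Thirring conjectured that $K_d=K_d^{(1)}$ for $d=1,2$ and that $K_d=K_d^{\rm sc}$ for $d\geq3$. For the sums of the $\gamma$th powers of the eigenvalues, the semiclassical constant is optimal when $\gamma\geq3/2$~\cite{LT76,AL,LW}. In dimension one, the one-bound-state constant was shown to be optimal for $\gamma=1/2$ in~\cite{HLT}, for $\gamma=1$ by Read and Schulz~\cite{RS}, and for all $1/2<\gamma<3/2$ in~\cite{OAI1,OAI2}. For $d\geq2$ the best published estimate at $\gamma=1$ is $K_d\geq(3/4)^{1/d}K_d^{\rm sc}$, also from~\cite{RS}. Frank, Gontier and Lewin proved that two solitons bind when $\gamma>\max(0,2-d/2)$~\cite{FGL-NLS}. They then conjectured in~\cite{FGL-periodic} that there is always an optimizer which is periodic or has finitely many bound states. More background can be found in~\cite{Frank}.

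We now add a potential $W$ which does not appear on the right side of~\eqref{eq:LT}. We only ask that it consumes at most a fraction $\beta$ of the kinetic energy:
\begin{equation}
W\in L^1_{\rm loc}(\R^d,\R),\qquad \int_{\R^d}\big(\beta|\nabla f|^2+W|f|^2\big)\geq0\quad\text{for all }f\in C_c^\infty(\R^d).
\label{eq:W}
\end{equation}
Examples are subcritical Hardy potentials, and any bounded or periodic potential after a suitable shift of the energy. For $\beta=0$ the condition means that $W\geq0$, and we are back to~\eqref{eq:LT}.

\begin{thm}[Sharp inequality with a background]\label{thm:spectral}
Let $d\in\{2,3,4\}$ and $1/2\leq\beta<1$. For all $W$ satisfying~\eqref{eq:W} and all $V\in L^{1+d/2}(\R^d,\R)$, we have
\begin{equation}
\sum_{n\geq1}\lambda_n(-\Delta+W+V)_-\leq\frac{L^{(1)}_{1,d}}{(1-\beta)^{d/2}}\int_{\R^d}V_-^{1+\frac d2}.
\label{eq:spectral}
\end{equation}
Equality holds for $W=\beta(1-Q^{4/d})$ and $V=-(1-\beta)Q^{4/d}$.
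\end{thm}

The dual statement involves the von Weizs\"acker energy $\int|\nabla\sqrt{\rho_\Gamma}|^2$. For operators commuting with the translations of a lattice, $\VTr$ and $\fint$ denote the trace and the integral per unit volume, as in~\cite{FGL-periodic}.

\begin{thm}[Sharp kinetic energy inequality]\label{thm:kinetic}
Let $d\in\{2,3,4\}$ and $1/2\leq\beta<1$. For every $0\leq\Gamma\leq1$ with $\tr(1-\Delta)\Gamma<\infty$, we have
\begin{equation}
\tr(-\Delta)\Gamma\geq\beta\int_{\R^d}|\nabla\sqrt{\rho_\Gamma}|^2+(1-\beta)\,K_d^{(1)}\int_{\R^d}\rho_\Gamma^{p}.
\label{eq:kinetic}
\end{equation}
If $\Gamma\neq0$, equality holds exactly when $\Gamma$ is the rank-one projection onto a soliton. For every non-zero periodic $0\leq\Gamma\leq1$ with $\VTr(1-\Delta)\Gamma<\infty$, we have
\begin{equation}
\VTr(-\Delta)\Gamma>\beta\fint|\nabla\sqrt{\rho_\Gamma}|^2+(1-\beta)\,K_d^{(1)}\fint\rho_\Gamma^{p}.
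\label{eq:periodic}
\end{equation}
\end{thm}

Theorem~\ref{thm:kinetic} is proved in Sections~\ref{sec:matrix} and~\ref{sec:proof} and in Appendix~\ref{app:equality}. It implies the first theorem by the usual duality argument.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $u_1,\dots,u_N\in C_c^\infty(\R^d)$ be orthonormal and let $\rho=\sum_j|u_j|^2$. By mollification, \eqref{eq:W} applies to the compactly supported Lipschitz function $\sqrt\rho$. Hence~\eqref{eq:kinetic} gives
$$\sum_{j=1}^N\langle u_j,(-\Delta+W+V)u_j\rangle\geq\int_{\R^d}\Big((1-\beta)K_d^{(1)}\rho^p-V_-\rho\Big).$$
We minimize the integrand over $\rho\geq0$ and obtain~\eqref{eq:spectral} from the variational principle. For the potentials in the statement, $Q$ is a positive solution of $(-\beta\Delta+W)Q=0$, so that~\eqref{eq:W} holds. Moreover $(-\Delta+W+V)Q=-(1-\beta)Q$, and the right side of~\eqref{eq:spectral} equals $1-\beta$.
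\end{proof}

Let us compare~\eqref{eq:kinetic} with earlier bounds. The endpoint $\beta=1$ is the Hoffmann-Ostenhof inequality~\cite{HO}. Averaging it with~\eqref{eq:LT_dual} gives~\eqref{eq:kinetic} with $K_d$ in place of $K_d^{(1)}$. The approximate values of the resulting constants are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
& From~\cite{RS} & From the Lieb-Thirring conjecture & Theorem~\ref{thm:kinetic}\\
\hline
$d=2$ & 5.44 & 5.85 & 5.85\\
$d=3$ & 8.28 & 9.12 & 9.58\\
\hline
\end{tabular}
\end{center}
Thus in 2D we confirm a sharp consequence of the conjecture, and \textbf{in 3D we get a larger constant than the conjecture would give}. The bounds of Nam~\cite{Nam} and of Seiringer and Solovej~\cite{SS} also contain a gradient term, but with a negative coefficient.

For the inequalities~\eqref{eq:spectral} and~\eqref{eq:kinetic}, the alternative proposed in~\cite{FGL-periodic} is therefore decided: \textbf{one bound state is optimal, and neither clusters nor crystals are}. For $d=3,4$ this is false at $\beta=0$, since solitons bind~\cite{FGL-NLS}. So the nature of the optimizers changes with $\beta$.

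Let $\beta_c(d)$ be the smallest $\beta\geq0$ for which~\eqref{eq:kinetic} holds. By the Hoffmann-Ostenhof inequality it then holds for all larger $\beta\leq1$. The uniform gas and Theorem~\ref{thm:kinetic} give
$$\max\Big(0,\,1-K_d^{\rm sc}/K_d^{(1)}\Big)\leq\beta_c(d)\leq\frac12,\qquad d=2,3,4,$$
whereas $\beta_c(1)=0$ by~\cite{RS}. The lower bound is $0$ in 2D and about $0.048$ in 3D. We do not expect $1/2$ to be the true threshold.

\begin{conjecture}[Value of the threshold]
We have $\beta_c(2)=0$ and $\beta_c(3)=1-K_3^{\rm sc}/K_3^{(1)}$.
\end{conjecture}

The first statement is the Lieb-Thirring conjecture in 2D, and the second one would imply it in 3D. Our method does not reach $\beta<1/2$.

\section{A Gagliardo-Nirenberg inequality for matrices}\label{sec:matrix}

We embed the fermionic problem into a larger one, for functions with values in Hermitian matrices. The advantage is that matrices can be ordered, so that the maximum principle becomes available. We write $\|X\|$ for the operator norm, $\|X\|_{\rm HS}$ for the Hilbert-Schmidt norm, and $\{X,Y\}=XY+YX$.

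\begin{thm}[Matrix Gagliardo-Nirenberg inequality]\label{thm:matrix}
Let $d\in\{2,3,4\}$ and $N\geq1$. For every $H^1$ function $\Phi$ from $\R^d$ to the Hermitian $N\times N$ matrices, we have
\begin{equation}
\Big\|\int_{\R^d}\Phi^2\Big\|^{\frac2d}\int_{\R^d}\|\nabla\Phi\|_{\rm HS}^2\geq K_d^{(1)}\int_{\R^d}\tr|\Phi|^{2p}.
\label{eq:matrix}
\end{equation}
The same holds for functions with values in the self-adjoint Hilbert-Schmidt operators on a separable Hilbert space.
\end{thm}

The point is that the mass enters through the operator norm of $\int\Phi^2$ and not through its trace. There is equality for any diagonal $\Phi$ whose entries are $L^2$-normalized solitons, with arbitrary centers and scales. If these are far apart, the largest eigenvalue of $\Phi(x)$ has mass close to $N$. This is why~\eqref{eq:matrix} does not follow by applying~\eqref{eq:GN} to the eigenvalues.

\begin{proof}[Proof of~\eqref{eq:kinetic}]
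Let $u(x)=\Gamma^{1/2}(x,\cdot)$. This is an $H^1$ function with values in the Hilbert space $L^2(\R^d)$, and
$$|u|^2=\rho_\Gamma,\qquad\int_{\R^d}|\nabla u|^2=\tr(-\Delta)\Gamma,\qquad\int_{\R^d}uu^*\leq1.$$
Where $u\neq0$, let $\Pi=uu^*/|u|^2$ and $\Pi^\perp=1-\Pi$. We set
\begin{equation}
w=|u|,\qquad\Phi=w\,\Pi,
\label{eq:def_Phi}
\end{equation}
with $\Phi=0$ where $u=0$. Then $\Phi$ is a Lipschitz function of $u$, and $\Phi^2=uu^*$. Since $w^2\,\nabla\Pi=(\Pi^\perp\nabla u)u^*+u(\Pi^\perp\nabla u)^*$, we have almost everywhere
$$\|\nabla\Phi\|^2_{\rm HS}=|\nabla w|^2+2|\Pi^\perp\nabla u|^2,\qquad|\nabla u|^2\geq|\nabla w|^2+|\Pi^\perp\nabla u|^2.$$
For $\beta\geq1/2$ it follows that
\begin{equation}
|\nabla u|^2-\beta|\nabla w|^2\geq(1-\beta)\|\nabla\Phi\|^2_{\rm HS}.
\label{eq:pointwise}
\end{equation}
As $\int\Phi^2\leq1$ and $\tr\Phi^{2p}=\rho_\Gamma^p$, the inequality~\eqref{eq:kinetic} follows from~\eqref{eq:matrix}.
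\end{proof}

The quantity $\|\nabla\Phi\|_{\rm HS}^2$ is a form of the Wigner-Yanase information~\cite{WY} of the family of states $uu^*$. It does not see the phase of $u$, and~\eqref{eq:pointwise} remains true with $(\nabla+i\mathbf A)u$ in place of $\nabla u$. Hence~\eqref{eq:spectral} holds with the same constant for any magnetic potential $\mathbf A\in L^2_{\rm loc}(\R^d,\R^d)$.

\section{Proof of the matrix inequality}\label{sec:proof}

We first treat radial functions and then show that this case is enough. Both steps require $3/2\leq p\leq2$, that is, $2\leq d\leq4$. We denote by $B$ the open unit ball of $\R^d$.

\subsection{Radial functions}

The main tool is the matrix of the mass contained in the ball of radius $r$. The cumulative mass was used as a variable in 1D by Benguria and Loss~\cite{BenLos}, and its matrix version is due to Read and Schulz~\cite{RS}. They complete a square with an explicit function of this matrix. No explicit function is available here, so we build ours from $Q$.

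We regard $Q$ as a function of the radius $z>0$. The map
$$z\mapsto m=\int_0^zQ(s)^2s^{d-1}\,\rd s$$
is a diffeomorphism from $(0,\infty)$ onto $(0,m_*)$, where $m_*=\|Q\|_2^2/|\mathbb S^{d-1}|$. We consider
\begin{equation}
\sigma=z^dQ^2,\quad v=\sigma^{p-1},\quad h=-\frac{z\,\partial_zQ}{Q},\quad\delta=\sigma\Big(h^2-(d-2)h+\frac vp-z^2\Big)
\label{eq:functions}
\end{equation}
as smooth functions of $m$, and a prime denotes $\rd/\rd m$. Let
$$\theta=\frac d2-1\in\Big\{0,\frac12,1\Big\},$$
and let $g$ be a primitive of $\frac{p-1}p\,v^{-\theta}=\frac{p-1}p\,v/\sigma$. We write $f[a,b]=(f(a)-f(b))/(a-b)$ for divided differences, with $f[a,a]=f'(a)$.

\begin{lem}\label{lem:soliton}
On $(0,m_*)$ we have $\delta>0$ and
\begin{equation}
h'=g'+\frac\delta{\sigma^2},\qquad\frac{\delta'}2=\frac{2\delta}\sigma+(d-2)h-h^2-\frac{2-p}p\,v.
\label{eq:identities}
\end{equation}
Moreover, for all $a,b\in(0,m_*)$,
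\begin{equation}
g[a,b]\geq\frac{p-1}p\left(\frac{v(a)+v(b)}2+\frac p4\big(h(a)-h(b)\big)^2\right)^{-\theta}.
\label{eq:divided}
\end{equation}
\end{lem}

\begin{proof}
We have $\delta=z^2P$, where
$$P=z^d\Big((\partial_zQ)^2+\frac{Q^{2p}}p-Q^2\Big)+(d-2)z^{d-1}Q\,\partial_zQ$$
is the Pohozaev function familiar from uniqueness proofs for~\eqref{eq:Q}, see for instance~\cite{SW}. The equation~\eqref{eq:Q} gives
\begin{equation}
\partial_zP=2z^{d-1}Q^2\Big(\frac{p-1}p\,Q^{2p-2}-1\Big).
\label{eq:Pohozaev}
\end{equation}
The last factor is decreasing and $P$ vanishes at $0$ and at $\infty$. Hence $P>0$ in between.

Next, we note that $\sigma\,\rd/\rd m=z\,\partial_z$ and $v=z^2Q^{2p-2}$. From~\eqref{eq:Q} we find
\begin{equation}
\sigma'=d-2h,\qquad\sigma h'=v-z^2+h^2-(d-2)h=\frac{p-1}p\,v+\frac\delta\sigma,
\label{eq:ODE}
\end{equation}
which contains the first identity in~\eqref{eq:identities}. From~\eqref{eq:Pohozaev} we get $\delta'/2=\delta/\sigma+\frac{p-1}pv-z^2$. Eliminating $z^2$ by means of the definition of $\delta$ gives the second identity.

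For~\eqref{eq:divided} we may assume $a<b$. Let $g_0=g(a)$, $g_1=g(b)$ and $\ell=h(b)-h(a)$. Since $h'>g'>0$, we have $0<g_1-g_0\leq\ell$. We use $g$ as a variable. By~\eqref{eq:ODE} we have $\rd v/\rd g=p(d-2h)$, so the remainder formula for the trapezoidal rule gives
\begin{align*}
\frac1{g_1-g_0}\int_{g_0}^{g_1}v\,\rd g-\frac{v(a)+v(b)}2&=\frac p{g_1-g_0}\int_{g_0}^{g_1}(g-g_0)(g_1-g)\,\frac{\rd h}{\rd g}\,\rd g\\
&\leq\frac p4(g_1-g_0)\,\ell\leq\frac p4\,\ell^2.
\end{align*}
On the other hand,
$$\frac1{g[a,b]}=\frac p{p-1}\;\frac1{g_1-g_0}\int_{g_0}^{g_1}v^\theta\,\rd g.$$
Since $0\leq\theta\leq1$, Jensen's inequality yields~\eqref{eq:divided}.
\end{proof}

We also need a matrix version of Young's inequality $R^p\leq(p-1)v^{-\theta}R^2+(2-p)vR$. Its proof is in Appendix~\ref{app:Young}.

\begin{lem}\label{lem:Young}
Let $d\in\{2,3,4\}$, $v_1,\dots,v_N>0$ and $H={\rm diag}(h_1,\dots,h_N)$ with $h_j\in\R$. Set
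$$\omega_{jk}=\frac{v_j+v_k}2+\frac p4(h_j-h_k)^2.$$
Then, for every matrix $Y\geq0$ and with $R=Y^2$,
\begin{equation}
\tr R^p\leq(p-1)\sum_{j,k}\omega_{jk}^{-\theta}|R_{jk}|^2+(2-p)\sum_jv_jR_{jj}+\frac p4\big\|[H,Y]\big\|^2_{\rm HS}.
\label{eq:Young}
\end{equation}
\end{lem}

\begin{prop}[Radial case]\label{prop:radial}
The inequality~\eqref{eq:matrix} holds for every radial $\Phi\in C^1(\overline B)$ which is positive definite in $B$, vanishes on $\partial B$ and is extended by zero.
\end{prop}

\begin{proof}
By homogeneity and the value of $K_d^{(1)}$ in~\eqref{eq:GN}, it suffices to prove that
$$\mathcal E:=\int_0^1\Big(\|\partial_r\Phi\|_{\rm HS}^2-\frac1p\tr\Phi^{2p}\Big)r^{d-1}\rd r\geq0\quad\text{whenever}\quad\Big\|\int_0^1\Phi^2r^{d-1}\rd r\Big\|<m_*.$$
We use the variable $t=\log r\leq0$, denote $\rd/\rd t$ by a dot, and set
$$Y=r^{\frac d2}\Phi,\qquad R=Y^2,\qquad A=\int_0^r\Phi(s)^2s^{d-1}\rd s,\qquad H=h(A).$$
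Then $\dot A=R$, and the spectrum of $A$ lies in $(0,m_*)$, so that $H$ is a $C^1$ function of $t$. We have
$$\mathcal E=\int_{-\infty}^0e^{-2t}\,\mathcal L\,\rd t,\qquad\mathcal L=\Big\|\dot Y-\frac d2Y\Big\|_{\rm HS}^2-\frac1p\tr R^p.$$
We expand $\|\dot Y-\frac d2Y+\frac12\{H,Y\}\|^2_{\rm HS}\geq0$ and use $\|\{H,Y\}\|_{\rm HS}^2=4\tr H^2R-\|[H,Y]\|^2_{\rm HS}$. This gives
$$\Big\|\dot Y-\frac d2Y\Big\|_{\rm HS}^2\geq-\tr H\dot R+\tr(dH-H^2)R+\frac14\big\|[H,Y]\big\|^2_{\rm HS}.$$
Therefore $\mathcal M:=\mathcal L+e^{2t}\frac{\rd}{\rd t}\big(e^{-2t}\tr HR\big)$ satisfies
\begin{equation}
\mathcal M\geq\tr\dot HR+\frac14\big\|[H,Y]\big\|^2_{\rm HS}-\frac1p\tr R^p+\tr\big((d-2)H-H^2\big)R.
\label{eq:square}
\end{equation}

We fix $t$ and work in an orthonormal eigenbasis of $A$, with eigenvalues $m_j$. An index $j$ on one of the functions~\eqref{eq:functions} means its value at $m_j$. By the Daleckii-Krein formula~\cite[Thm.~V.3.3]{Bhatia}, we have $\dot H_{jk}=h[m_j,m_k]R_{jk}$. By Lemma~\ref{lem:soliton} the function $h-g$ is increasing, with derivative $\delta/\sigma^2$. Dropping its off-diagonal divided differences, we obtain
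$$\tr\dot HR\geq\sum_{j,k}g[m_j,m_k]\,|R_{jk}|^2+\sum_j\frac{\delta_j}{\sigma_j^2}R_{jj}^2.$$
For the first sum, \eqref{eq:divided} and Lemma~\ref{lem:Young} give
$$\sum_{j,k}g[m_j,m_k]\,|R_{jk}|^2+\frac14\big\|[H,Y]\big\|^2_{\rm HS}-\frac1p\tr R^p\geq-\frac{2-p}p\sum_jv_jR_{jj}.$$
In the second sum we use $R_{jj}^2\geq2\sigma_jR_{jj}-\sigma_j^2$. Inserting these bounds in~\eqref{eq:square} and using the second identity in~\eqref{eq:identities}, we find
\begin{align*}
\mathcal M&\geq\sum_j\Big(\frac{2\delta_j}{\sigma_j}+(d-2)h_j-h_j^2-\frac{2-p}pv_j\Big)R_{jj}-\sum_j\delta_j\\
&=\frac12\tr\delta'(A)\dot A-\tr\delta(A)=\frac{e^{2t}}2\frac{\rd}{\rd t}\Big(e^{-2t}\tr\delta(A)\Big).
\end{align*}
We have thus proved that
$$e^{-2t}\mathcal L\geq\frac{\rd}{\rd t}\left(e^{-2t}\tr\Big(\frac12\delta(A)-HR\Big)\right).$$
As $m\to0$ we have $h=O(m^{2/d})$ and $\delta=O(m^{1+2/d})$. Since $A$ and $R$ are $O(e^{dt})$, the boundary term at $t=-\infty$ vanishes. At $t=0$ we have $R=0$. Hence $\mathcal E\geq\frac12\tr\delta(A|_{t=0})\geq0$.
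\end{proof}

\subsection{Moving planes for matrices}

We now adapt the method of Gidas, Ni and Nirenberg~\cite{GNN}, in the form given by Berestycki and Nirenberg~\cite{BN}, to the order of Hermitian matrices. The nonlinearity $X\mapsto X^{2p-1}$ does not preserve this order. It does, however, satisfy a null-eigenvector condition, as in Hamilton's maximum principle for tensors~\cite{Hamilton}. The next lemma is closely related to the conditional positivity of the Loewner matrices of $t^\alpha$ for $2\leq\alpha\leq3$~\cite{BS}.

\begin{lem}\label{lem:null}
Let $2\leq\alpha\leq3$ and $0\leq X_0,X_1\leq\Lambda$. Let $\mu$ be the lowest eigenvalue of $D=X_1-X_0$, with unit eigenvector $e$. Then
$$\langle e,(X_1^\alpha-X_0^\alpha)e\rangle\geq-\alpha\Lambda^{\alpha-1}|\mu|.$$
\end{lem}

\begin{proof}
By continuity we may assume that $X_0,X_1>0$. Let $X=X_0+sD$ with $0\leq s\leq1$. Writing $X^\alpha=X\,X^{\alpha-2}X$, we get
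$$\frac{\rd}{\rd s}X^\alpha=DX^{\alpha-1}+X^{\alpha-1}D+X\,\mathcal T(D)\,X,$$
where $\mathcal T$ is the differential at $X$ of the map $X\mapsto X^{\alpha-2}$. This map is operator monotone since $0\leq\alpha-2\leq1$~\cite[Thm.~V.1.9]{Bhatia}, so $\mathcal T$ preserves positivity. Thus $D\geq\mu$ implies $\mathcal T(D)\geq\mu\mathcal T(1)=\mu(\alpha-2)X^{\alpha-3}$. Using also $De=\mu e$, we obtain
$$\frac{\rd}{\rd s}\langle e,X^\alpha e\rangle\geq\alpha\mu\langle e,X^{\alpha-1}e\rangle,$$
and we integrate over $s$.
\end{proof}

\begin{prop}[Symmetry]\label{prop:symmetry}
Let $2\leq\alpha\leq3$, $a,b>0$, and let $M$ be a constant Hermitian matrix. Let $\Phi\in C^2(\overline B)$ satisfy $\Phi\geq0$ and
\begin{equation}
-a\Delta\Phi+\{M,\Phi\}=\Phi^\alpha+b\quad\text{in }B,\qquad\Phi=0\quad\text{on }\partial B.
\label{eq:EL}
\end{equation}
Then $\Phi$ is radial and positive definite in $B$.
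\end{prop}

\begin{proof}
We start with a remark on the lowest eigenvalue $\mu(x)$ of a Hermitian function $D(x)$ with bounded continuous second derivatives. Being the minimum of the functions $\langle e,D(x)e\rangle$ over unit vectors $e$, it is Lipschitz and semiconcave. So $\Delta\mu$ is a measure with non-positive singular part, and $\mu$ is twice differentiable almost everywhere. At such a point $x$ we have $\Delta\mu(x)\leq\langle e,\Delta D(x)e\rangle$ for any corresponding unit eigenvector $e$, because $\langle e,D(\cdot)e\rangle$ touches $\mu$ from above. Hence a pointwise lower bound on $-\langle e,\Delta D(x)e\rangle$ gives the same lower bound on $-\Delta\mu$ in the sense of distributions.

For $D=\Phi$, this remark and~\eqref{eq:EL} give $-a\Delta\mu+2\|M\|\mu\geq b>0$. By the strong maximum principle $\mu>0$ in $B$, that is, $\Phi$ is positive definite.

Now let $0<\tau<1$ and $\Sigma_\tau=\{x\in B:\ x_1>\tau\}$. Let $\mu_\tau$ be the lowest eigenvalue of
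$$D_\tau(x)=\Phi(2\tau-x_1,x_2,\dots,x_d)-\Phi(x),\qquad x\in\overline{\Sigma_\tau}.$$
It vanishes on the flat part of $\partial\Sigma_\tau$ and is positive on the rest of the boundary. For a corresponding unit eigenvector we have $\langle e,\{M,D_\tau\}e\rangle=2\mu_\tau\langle e,Me\rangle$. Together with Lemma~\ref{lem:null} this gives
\begin{equation}
-\Delta\mu_\tau\geq-C|\mu_\tau|\quad\text{in }\Sigma_\tau,
\label{eq:mu}
\end{equation}
with $C$ independent of $\tau$.

The argument is now scalar. Testing~\eqref{eq:mu} against $(\mu_\tau)_-\in H^1_0(\Sigma_\tau)$ gives $\int|\nabla(\mu_\tau)_-|^2\leq C\int(\mu_\tau)_-^2$. By the Faber-Krahn inequality there is thus $c>0$, independent of $\tau$, such that $\{\mu_\tau<0\}$ is empty as soon as its measure is less than $c$. In particular $\mu_\tau\geq0$ for $\tau$ close to $1$. Let $(\tau_0,1)$ be the largest interval on which this holds, and suppose that $\tau_0>0$. Then $\mu_{\tau_0}\geq0$ is not identically zero, so it is positive in $\Sigma_{\tau_0}$ by~\eqref{eq:mu} and the strong maximum principle. By continuity, $\{\mu_\tau<0\}$ has measure less than $c$ for all $\tau$ near $\tau_0$, and is then empty. This contradicts the choice of $\tau_0$.

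Hence $\tau_0=0$, and $\Phi(-x_1,x_2,\dots,x_d)\geq\Phi(x)$ for $x_1\geq0$. The same holds in every direction, including the opposite one. So $\Phi$ is invariant under all reflections fixing the origin, and it is radial.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:matrix}}

For a Hermitian $\Phi\in H_0^1(B,\C^{N\times N})$ and $n\in\N$, we set
$$T(\Phi)=\int_B\|\nabla\Phi\|^2_{\rm HS},\qquad G=\int_B\Phi^2,\qquad S(\Phi)=(\tr G^n)^{\frac1n}.$$
By the Poincar\'e inequality in the unit ball we have $\|G\|\leq S(\Phi)\leq\tr G\leq T(\Phi)$. For $0<\eps<2/d$ and $\Phi\neq0$, we consider
$$J(\Phi)=\frac{\int_B\tr|\Phi|^{2p}+\eps\big|\int_B\tr\Phi\big|^{2p}}{T(\Phi)^{1+\eps}\,S(\Phi)^{\frac2d-\eps}},$$
which is homogeneous of degree zero. When $S(\Phi)=1$, the numerator is at most $C_NT(\Phi)$, by~\eqref{eq:GN} applied to the entries of $\Phi$. Hence a maximizing sequence normalized by $S=1$ is bounded in $H^1_0(B)$. This space embeds compactly into $L^{2p}(B)$, so $J$ has a maximizer $\Phi_0$.

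For Hermitian matrices we have $\||X|-|Y|\|_{\rm HS}\leq\|X-Y\|_{\rm HS}$, as one sees by expanding both sides in eigenbases of $X$ and $Y$. Therefore $J(|\Phi_0|)\geq J(\Phi_0)$, and we may assume that $\Phi_0\geq0$. The Euler-Lagrange equation is then~\eqref{eq:EL}, with some $a,b>0$, with $M$ a multiple of $G^{n-1}$, and with
$$\alpha=2p-1=1+\frac4d\in[2,3].$$
This exponent is subcritical and $X\mapsto X^\alpha$ is locally Lipschitz, so elliptic regularity gives $\Phi_0\in C^2(\overline B)$. By Proposition~\ref{prop:symmetry} we can apply Proposition~\ref{prop:radial} to $\Phi_0$. Using $\|G\|\leq S\leq T$ and $|\int_B\tr\Phi_0|^2\leq C_NS(\Phi_0)$, we conclude that
$$J(\Phi)\leq J(\Phi_0)\leq\frac1{K_d^{(1)}}+C_N'\,\eps\qquad\text{for all }\Phi\neq0.$$
Letting $\eps\to0$ and $n\to\infty$ at fixed $\Phi$ proves~\eqref{eq:matrix} in $H^1_0(B)$. By scaling and density it holds in $H^1(\R^d)$.

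Finally, if $\Phi$ takes values in Hilbert-Schmidt operators, we apply this to $E\Phi E$, where $E$ is a finite-rank projection. We have $\int(E\Phi E)^2\leq E(\int\Phi^2)E$ and $\|E\nabla\Phi E\|_{\rm HS}\leq\|\nabla\Phi\|_{\rm HS}$. The result follows from Fatou's lemma as $E$ increases to the identity.\qed

\appendix

\section{Cases of equality and periodic states}\label{app:equality}

We complete here the proof of Theorem~\ref{thm:kinetic}. Let $u$, $w$, $\Pi$ and $\Phi$ be as in~\eqref{eq:def_Phi}. If $\Gamma$ is periodic, then $u\in H^1_{\rm loc}$ and we still have $\int_{\R^d}uu^*\leq1$. Moreover $u(x+\ell)=U_\ell u(x)$ for every lattice vector $\ell$, where $U_\ell$ is the translation by $\ell$ in $L^2(\R^d)$.

Let $\Psi\in H^1_{\rm loc}$ be a self-adjoint Hilbert-Schmidt valued function with $\Psi(x+\ell)=U_\ell\Psi(x)U_\ell^*$ and with $\int_{\R^d}\Psi^2$ bounded. We apply~\eqref{eq:matrix} to $\chi\Psi$, where $0\leq\chi\leq1$ equals one on a large ball and drops to zero in a layer of unit width. Dividing by the volume, we obtain in the limit
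\begin{equation}
\Big\|\int_{\R^d}\Psi^2\Big\|^{\frac2d}\fint\|\nabla\Psi\|_{\rm HS}^2\geq K_d^{(1)}\fint\tr|\Psi|^{2p}.
\label{eq:matrix_per}
\end{equation}
With $\Psi=\Phi$ and~\eqref{eq:pointwise}, this gives the non-strict form of~\eqref{eq:periodic}.

Assume now that $\Gamma\neq0$ gives equality, in the finite or in the periodic case. Then $\|\nabla\Phi\|^2_{\rm HS}$ and $K_d^{(1)}w^{2p}$ have the same integral, over $\R^d$ or over a unit cell respectively.

\medskip

\noindent\textbf{The projection $\Pi$ has zero gradient.} Let $e\in L^2(\R^d)$ have compact support, and let $0\leq\eta\leq1$ be smooth and supported in a small ball. We set
$$Z=\eta\,w\,(\Pi^\perp e)(\Pi^\perp e)^*.$$
This is an $H^1$ function with $\Phi Z=Z\Phi=0$. The formula for $\nabla\Pi$ in Section~\ref{sec:matrix} gives
$$\tr(\nabla\Phi\cdot\nabla Z)=-2\eta\,\big|\langle e,\Pi^\perp\nabla u\rangle\big|^2.$$
In the periodic case we extend $Z$ by $Z(x+\ell)=U_\ell Z(x)U_\ell^*$. The operator $\int_{\R^d}Z^2$ is then still bounded, because $Z^2\leq C(w^2ee^*+uu^*)$ on the support of $\eta$ and $\sum_\ell U_\ell ee^*U_\ell^*$ is bounded. Hence
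$$\int_{\R^d}(\Phi+sZ)^2\leq1+Cs^2,\qquad\tr|\Phi+sZ|^{2p}\geq w^{2p}.$$
We apply~\eqref{eq:matrix} or~\eqref{eq:matrix_per} to $\Phi+sZ$. The term of first order in $s$ must vanish. Since $e$ and $\eta$ are arbitrary, we get $\Pi^\perp\nabla u=0$ almost everywhere. In particular $\|\nabla\Phi\|_{\rm HS}=|\nabla w|$.

\medskip

\noindent\textbf{Splitting into solitons.} If $F$ is a smooth function of finitely many matrix elements of $\Pi$, the chain rule now gives $\nabla(wF(\Pi))=F(\Pi)\nabla w$. By a monotone class argument this extends to all bounded Borel functions $F$.

The image of the measure $w^2\rd x$ under $\Pi$ is purely atomic. Indeed, let $\chi\in C_c^\infty(\R^d)$ and $\eps>0$. The set $\Omega$ where $\Pi(x)$ is not an atom can be split into finitely many sets of the form $\{\Pi\in\mathcal B\}$, on each of which $\int\chi^2w^2\leq\eps$. Applying~\eqref{eq:GN} to each piece and summing gives $K_d^{(1)}\int_\Omega|\chi w|^{2p}\leq\eps^{2/d}\int|\nabla(\chi w)|^2$. So $w=0$ on $\Omega$.

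Let $\Pi_j$ be the atoms and $w_j=w\,\mathbf 1(\Pi=\Pi_j)$. These non-zero functions live on disjoint sets, and $|\nabla w|^2=\sum_j|\nabla w_j|^2$. From $\int uu^*\leq1$ we get $\int w_j^2\leq1$. In the periodic case the lattice permutes the $w_j$ freely, because they are square integrable. An integral over a unit cell is then a sum of integrals over $\R^d$, one for each orbit.

In both cases our equality, together with~\eqref{eq:GN}, forces each $w_j$ to be a normalized soliton. Solitons are positive everywhere, so there is only one index $j$. This is impossible in the periodic case, which proves~\eqref{eq:periodic}. In the finite case $\Pi$ is constant, so that $\Gamma=|\psi\rangle\langle\psi|$ where $|\psi|$ is a normalized soliton. Equality in~\eqref{eq:pointwise} gives $|\nabla\psi|=|\nabla|\psi||$, hence $\psi$ has a constant phase. Conversely, such a $\Gamma$ gives equality by~\eqref{eq:GN}.\qed

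\section{Proof of Lemma~\ref{lem:Young}}\label{app:Young}

For a Hermitian matrix $X$ we have
\begin{equation}
\sum_{j,k}\omega_{jk}|X_{jk}|^2=\sum_jv_j(X^2)_{jj}+\frac p4\big\|[H,X]\big\|^2_{\rm HS}.
\label{eq:omega}
\end{equation}
Let $F=R^{p-1}$. We claim that
\begin{equation}
\sum_{j,k}\omega_{jk}^\theta|F_{jk}|^2\leq(1-\theta)\tr R^p+\theta\Big(\sum_jv_jR_{jj}+\frac{10}9\cdot\frac p4\big\|[H,Y]\big\|^2_{\rm HS}\Big).
\label{eq:claim}
\end{equation}
This implies the lemma. Indeed, we insert~\eqref{eq:claim} into
$$2\tr R^p=2\tr RF\leq\sum_{j,k}\omega_{jk}^{-\theta}|R_{jk}|^2+\sum_{j,k}\omega_{jk}^\theta|F_{jk}|^2$$
and multiply by $p-1$. Since $(p-1)(1+\theta)=1$ and $(p-1)\theta=2-p\leq1/2$, we obtain~\eqref{eq:Young}.

For $d=2$ we have $\theta=0$ and $F=R$, and~\eqref{eq:claim} is an identity. For $d=4$ we have $\theta=1$ and $F=Y$, and it follows from~\eqref{eq:omega}.

For $d=3$ we have $\theta=1/2$ and $F=Y^{4/3}$. We introduce $f_s(y)=y^{4/3}e^{-sy^{2/3}}$ and $F_s=f_s(Y)$ for $s\geq0$. To each entry of $F_s$ we apply the elementary inequality
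$$\sqrt\omega\,|\varphi(0)|^2\leq\int_0^\infty\big(|\varphi'(s)|^2+\omega|\varphi(s)|^2\big)\,\rd s.$$
We have $\int_0^\infty\|\partial_sF_s\|^2_{\rm HS}\,\rd s=\frac12\tr Y^{10/3}$ and $\int_0^\infty F_s^2\,\rd s=\frac12Y^2$. With~\eqref{eq:omega} this gives
$$\sum_{j,k}\sqrt{\omega_{jk}}\,|F_{jk}|^2\leq\frac12\tr R^p+\frac12\sum_jv_jR_{jj}+\frac p4\int_0^\infty\big\|[H,F_s]\big\|^2_{\rm HS}\,\rd s.$$
For every $y>0$,
$$\int_0^\infty|\partial_yf_s(y)|^2\,\rd s=\frac49\int_0^\infty(2-s)^2e^{-2s}\,\rd s=\frac59.$$
Hence $y\mapsto f_\cdot(y)$ is Lipschitz from $[0,\infty)$ to $L^2(0,\infty)$, with constant $\sqrt{5/9}$. In an eigenbasis of $Y$, with eigenvalues $y_a$, we conclude that
$$\int_0^\infty\big\|[H,F_s]\big\|^2_{\rm HS}\,\rd s=\sum_{a,b}|H_{ab}|^2\int_0^\infty|f_s(y_a)-f_s(y_b)|^2\,\rd s\leq\frac59\big\|[H,Y]\big\|^2_{\rm HS}.$$
This proves~\eqref{eq:claim} for $d=3$.\qed

\end{document}
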